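\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}

\title{A Metric Entropy Bound for Brouwer Fixed Points\\ and its Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximation schemes for anonymous games start from a small cover of the distributions that a player may face, and use the additive structure of those distributions to turn the cover into an equilibrium. We show that a small cover is enough on its own. Let $F$ be a $\Lambda$-Lipschitz self-map of a compact convex set $K\subseteq[0,1]^M$, and suppose that its range can be covered by $Q$ balls of radius $\ve$ in $\ell_\infty$. We find an $O(\ve)$-fixed point of $F$ in time $Q^{\poly(\log(\Lambda M)/\ve)}$, using only an oracle for $F$ and without being given the cover. The classical reduction to finite dimension takes time exponential in $Q$. We also prove a lower bound for every convex $K$. Together, the two bounds show that at constant accuracy the metric entropy of $K$ determines the logarithm of the query complexity of Brouwer's theorem, up to polylogarithmic factors and a constant change of scale.

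Our main application is a quasi-polynomial-time approximation scheme for every $n$-player, $s$-action game in which a player's payoff depends on her own action and on a common outcome with $N$ possible values. The running time is $N^{O(\ve^{-6}\log^4(ns/\ve))}$. The outcome may be an arbitrary randomized function of the action profile: we assume no symmetry, additivity, smoothness or bound on influence. For $k$-strategy anonymous games we obtain an $\ve$-approximate equilibrium in time $n^{O(k)}+2^{\tilde O(k/\ve^6)}$.
\end{abstract}

\section{Introduction}

Picture $n$ farmers, each deciding how much of a crop to plant. A farmer's profit depends on her own decision and on the market price. The price depends on everyone's decisions in a complicated way, which may involve the sizes of the farms, the weather and the rules of the exchange. The farmers can act in exponentially many ways, yet each of them feels the others through a single number. Does this make it easy to find a Nash equilibrium?

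The best understood case is that of \emph{anonymous games}, where the common signal is the number of players using each of $k$ strategies. Under a mixed profile this signal has a Poisson multinomial distribution (PMD). Daskalakis and Papadimitriou~\cite{DP15} gave a polynomial-time approximation scheme for fixed $k$. Daskalakis, De, Kamath and Tzamos~\cite{DDKT16}, and independently Diakonikolas, Kane and Stewart~\cite{DKS16}, made the dependence on $1/\ve$ quasi-polynomial. Liu~\cite{Liu26} recently showed that it cannot be polynomial, assuming the Exponential Time Hypothesis (ETH) for {\tt PPAD}.

The algorithms of~\cite{DDKT16,DKS16} have two steps. They first build a small cover of the distributions that the signal may have. Then, for each element of the cover, they look for near-best responses that reproduce it. The second step is a real obstacle, because each player may have several near-best responses and the $n$ choices must be coordinated. In~\cite{DDKT16} it is done by dynamic programming, which works because a limit theorem reduces a PMD to moments that add up over the players. The same two steps appear in algorithms for two-player games~\cite{ALSV13,Bar15}, with convex programming in the second. Neither tool applies to the farmers.

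We show that the second step can always be carried out, at quasi-polynomial cost in the size of the cover. The result is not specific to games, so we begin with fixed points.

\paragraph{A New Fixed Point Algorithm.}
Distances and Lipschitz constants refer to the $\ell_\infty$ norm unless we say otherwise. A point $x$ is an \emph{$\ve$-fixed point} of $F$ if $\|F(x)-x\|_\infty\le\ve$. An \emph{$\ve$-oracle} for $F:K\to K$ answers a query $x$ with a point of $K$ within distance $\ve$ of $F(x)$.

\begin{theorem}[Fixed Points from Covers]\label{thm:main}
Let $K\subseteq[0,1]^M$ be compact and convex, and let $F:K\to K$ be $\Lambda$-Lipschitz, where $\Lambda\ge1$. Suppose that $F(K)$ can be covered by $Q\ge2$ balls of radius $\ve$. Given $\ve$, $\Lambda$, a point of $K$ and an $\ve$-oracle for $F$, a deterministic algorithm finds a $550\ve$-fixed point of $F$ in time
\[
Q^{O(\ve^{-4}\log^2M\,\log(\Lambda M/\ve))}.
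\]
The algorithm is told neither $Q$ nor the cover.
\end{theorem}

Three simpler methods are available. A grid search takes time exponential in $M$. Schauder's projection~\cite{Sch30} onto a simplex with one vertex per ball takes time exponential in $Q$. Finally, one can try every point of a cover of radius $\ve/\Lambda$. In games $\Lambda$ grows with the number of players, and covers that fine are typically of exponential size. Theorem~\ref{thm:main} needs a cover only at the scale of the desired error, and its exponent depends on $\Lambda$ logarithmically.

Our proof moves the problem to a space whose dimension is roughly $\log Q$. In a Hilbert space one could use the Johnson--Lindenstrauss lemma, as Cohen, DeVore, Petrova and Wojtaszczyk~\cite{CDPW22} did in approximation theory. In $\ell_\infty$ that route is closed, since some $Q$-point sets need dimension $Q^{\Omega(1/C)}$ to embed with distortion $C$ in any normed space~\cite{Mat96}.

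We get around this by asking for less. We build a low-dimensional continuous code that reconstructs a vector well \emph{on average} over a given distribution $w$ on the coordinates. This is a Hilbert space problem. The code has to depend on $w$, but we show that $w$ can be replaced by a nearby Gibbs measure with a short description. We then add an adversary who puts $w$ on the coordinates that are reconstructed worst. At a fixed point of the enlarged system the average error is small and the adversary is best-responding, so the error is small in \emph{every} coordinate. The adversary appears only in the analysis. The algorithm simply searches the code space. Sections~\ref{sec:code} and~\ref{sec:alg} give the proof.

\paragraph{A Lower Bound for Every Convex Set.}
Let $Q(K,\ve)$ be the least number of balls of radius $\ve$ that cover $K$.

\begin{theorem}[Query Lower Bound]\label{thm:lower}
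There is a constant $c>0$ with the following property. Let $K\subseteq[0,1]^M$ be compact and convex, and let $Q=Q(K,\ve)$. Any randomized algorithm that finds an $(\ve/176)$-fixed point of every $(158M/\ve)$-Lipschitz map $F:K\to K$ with probability $2/3$ makes at least $\lfloor c\,Q^{c/\log^2(M/\ve)}\rfloor$ queries, even if the oracle is exact.
\end{theorem}

Thus, at constant accuracy and for Lipschitz constants that are a large enough polynomial in $M$, the logarithm of the query complexity on $K$ is its metric entropy $\log Q(K,\cdot)$, up to $\poly(\log M)$ factors and a constant change of scale. The proof, in Section~\ref{sec:lower}, finds a large cube in a coordinate projection of $K$ and plants a known hard instance there.

\paragraph{Equilibria from Covers.}
In an $n$-player game with $s$ actions per player and payoffs in $[0,1]$, let $U(x)\in[0,1]^{ns}$ list the expected payoff of every action of every player against the mixed profile $x$.

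\begin{theorem}[Equilibria from Covers]\label{thm:games}
Suppose that the set of all vectors $U(x)$ can be covered by $Q\ge2$ balls of radius $\ve$. Given oracle access to the payoffs, a randomized algorithm finds, with probability $9/10$, an $O(\ve)$-well-supported Nash equilibrium in time $Q^{O(\ve^{-4}\log^3(ns/\ve))}$.
\end{theorem}

One algorithm achieves this bound for all games. The cover need not be constructible, and its centers need not come from strategy profiles.

\paragraph{Games with a Common Outcome.}
We now return to the farmers. In a \emph{common-outcome game}, each action profile $a$ determines a distribution $\kappa(a)$ on a set $\Omega$ of $N$ outcomes. An outcome $\omega\sim\kappa(a)$ is drawn, and player $i$ receives $u_i(a_i,\omega)\in[0,1]$. We are given the tables $u_i$ and can sample from $\kappa(a)$. Nothing is assumed about $\kappa$.

\begin{theorem}[Common-Outcome Games]\label{thm:outcome}
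An $\ve$-approximate Nash equilibrium of an $n$-player, $s$-action common-outcome game with $N$ outcomes can be found, with probability $9/10$, in time
\[
N^{O(\ve^{-6}\log^4(ns/\ve))}.
\]
\end{theorem}

This is quasi-polynomial in the size $nsN$ of the tables. The class contains:
\begin{itemize}
\item anonymous games, and their weighted versions with polynomially bounded integer weights and a fixed number of strategies;
\item Cournot competition with integer quantities and an arbitrary demand curve;
\item elections under any voting rule, with arbitrary costs for casting each ballot;
\item all normal-form games, by taking the outcome to be the action profile.
\end{itemize}
The bound is tight up to the factor multiplying $\log N$ in its exponent, and under ETH for {\tt PPAD} that factor cannot be independent of $s$; see Section~\ref{sec:limits}.

Theorem~\ref{thm:outcome} does not follow directly from Theorem~\ref{thm:games}, because pivotal actions can make the set of payoff vectors large. We use the code only for the payoffs that players would get if they had no effect on the outcome. A player who is misled by these payoffs corrects her strategy. Each correction reveals information through the outcome, and the outcome carries only $\log N$ bits. So the corrections have small total mass and can be guessed. Section~\ref{sec:outcome} gives the details, as well as the following two consequences.

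\begin{corollary}[Anonymous Games]\label{cor:anon}
An $\ve$-approximate Nash equilibrium of an $n$-player, $k$-strategy anonymous game can be found, with probability $9/10$, in time
\[
\tilde O\big((n+k)kn^k\big)+2^{O(k\ve^{-6}\log^5(k/\ve))}.
\]
If the payoff tables have $S$ entries, the time is also at most $S^{O(\ve^{-6}\log^4(k/\ve))}$.
\end{corollary}

\begin{corollary}[Private Types]\label{cor:bayes}
Suppose that each player of a common-outcome game has one of $T$ private types, drawn independently from known priors, and that her payoff also depends on her type. With probability $9/10$, in time $\exp\big(O(s\,\ve^{-9}\log^2N\,\log^4(nsT/\ve))\big)$, we can find strategies under which no type of any player gains more than $\ve$ by deviating.
\end{corollary}

For example, Corollary~\ref{cor:bayes} applies to single-item auctions with independent private values, polylogarithmically many bid levels and any tie-breaking rule.

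\subsection{Comparison with Prior Work}

The scheme of~\cite{DDKT16} runs in time $n^{O(k^2)}2^{O(k^{5k}\log^{k+2}(1/\ve))}$, and that of~\cite{DKS16} is also doubly exponential in $k$. For fixed $k$ they remain preferable to Corollary~\ref{cor:anon}: they depend better on $\ve$, and they find well-supported equilibria. Cheng, Diakonikolas and Stewart~\cite{CDS17} gave an algorithm for approximate equilibria that applies once $n$ exceeds roughly $k^{11}/\ve^3$. Combined with exhaustive search for smaller $n$, it gives an exponent polynomial in $k$. Corollary~\ref{cor:anon} uses their algorithm for large $n$ and makes this exponent nearly linear.

Games with a general common signal were introduced by Kearns and Mansour~\cite{KM02}, and multi-dimensional aggregates were studied in~\cite{CKRW15}. Those algorithms need every player to have small influence on the signal, and payoffs to be Lipschitz in it. Theorem~\ref{thm:outcome} needs neither assumption, but takes quasi-polynomial time. For normal-form games it recovers the quasi-polynomial schemes of~\cite{LMM03,BBP14}, with a larger power of the logarithm. Goldberg and Roth~\cite{GR14} bound the query complexity of equilibria by the description length of the game, without an efficient algorithm. For first-price auctions with uniform tie-breaking, Chen and Peng~\cite{CP23} have a polynomial-time scheme.

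Several of our ingredients are known. The Hilbert space part of our code follows~\cite{CDPW22}. Replacing a distribution by a simple one that passes the same tests is a standard device; see for example~\cite{TTV09}. We sparsify by Maurey's sampling argument~\cite{Pis81}. The principle that few players can be pivotal is due to Al-Najjar and Smorodinsky~\cite{AS00}, and the sampling of product distributions in Section~\ref{sec:outcome} is that of~\cite{BBP14}.

\section{Preliminaries}

\subsection{Definitions}

Throughout, $M,n,s,N\ge2$ and $0<\ve,\delta\le1/2$. We write $\Delta_M$ for the set of distributions on $[M]$, and $t_+=\max\{t,0\}$. For vectors $x$ and $y$, the expressions $|x|$, $\sqrt x$, $e^x$ and $xy$ are taken coordinatewise. Relative entropy and mutual information use natural logarithms. Running times count oracle calls and operations on real numbers, including exponentials, logarithms and square roots.

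\begin{definition}
Let $U_{i,a}(x)$ be the expected payoff of player $i$ when she plays $a$ and the others follow the mixed profile $x$. Her \emph{regret} for $a$ is $R_{i,a}(x)=U_{i,a}(x)-\ip{x_i}{U_i(x)}$. The profile $x$ is an \emph{$\ve$-approximate Nash equilibrium} if all regrets are at most $\ve$. It is \emph{$\ve$-well-supported} if $x_i(a)>0$ implies $U_{i,a}(x)\ge\max_bU_{i,b}(x)-\ve$.
\end{definition}

\subsection{Miscellaneous Lemmata}

We use the standard inequalities
\begin{equation}\label{eq:metrics}
\dtv(v,w)\le\|\sqrt v-\sqrt w\|_2\le\sqrt{\KL(v\|w)},\qquad 2\dtv(v,w)^2\le\KL(v\|w).
\end{equation}
We also use Hoeffding's lemma~\cite{Hoe63}: if $X$ has mean zero and lies in an interval of length $b$, then $\E e^{X}\le e^{b^2/8}$.

\begin{fact}\label{fact:lip}
Let $f(x)$ be the expectation, under the mixed profile $x$, of a function of the pure profile with values in $[-1,1]$. Then $f$ is affine in each $x_i$, and $|f(x)-f(x')|\le\sum_i\|x_i-x_i'\|_1$. This applies to $U_{i,a}$ and to $R_{i,a}$.
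\end{fact}

\begin{fact}\label{fact:grid}
For $0<\eta\le1$, one can enumerate a set of $(O(1/\eta))^D$ points such that every point in the Euclidean ball of radius $6$ in $\R^D$ is within Euclidean distance $\eta$ of one of them. We call this set the \emph{$\eta$-grid}. It is a piece of the cubic lattice of side $\eta/\sqrt D$.
\end{fact}

\begin{lemma}[\cite{Alt94,LMM03}]\label{lem:sample}
Every convex combination of a set of vectors in $[0,1]^M$ is within distance $\delta$ of an average of $\lceil\ln(4M)/(2\delta^2)\rceil$ of them, with repetitions allowed.
\end{lemma}

\begin{lemma}[\cite{JL84,EIO02}]\label{lem:jl}
Given $m$ points $\psi_c$ in a Euclidean space, one can find in deterministic polynomial time points $y_c$ in dimension $O(\log(2m))$ such that $\|\psi_c-\psi_{c'}\|_2\le\|y_c-y_{c'}\|_2\le2\|\psi_c-\psi_{c'}\|_2$ for all $c,c'$.
\end{lemma}

\begin{lemma}[Soft Best Response]\label{lem:soft}
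For $p\in[0,1]^s$, let $r_\delta(p)\in\Delta_s$ give action $a$ probability proportional to $(p_a-\max_bp_b+\delta)_+$. Then $r_\delta(p)$ is supported on actions with $p_a\ge\max_bp_b-\delta$, and
\[
\|r_\delta(p)-r_\delta(p')\|_1\le(4s/\delta)\|p-p'\|_\infty .
\]
\end{lemma}
\begin{proof}
The unnormalized weights sum to at least $\delta$, and they change by at most $2s\|p-p'\|_\infty$ in $\ell_1$. Normalizing multiplies this change by at most $2/\delta$.
\end{proof}

\subsection{Results from \cite{ABCH97}, \cite{Bab16} and \cite{CDS17}}

A set $K\subseteq[0,1]^M$ \emph{$\gamma$-shatters} $I\subseteq[M]$ if there is $t\in\R^I$ such that, for every $\sigma\in\{\pm1\}^I$, some $x\in K$ has $\sigma_j(x_j-t_j)\ge\gamma$ for all $j\in I$.

\begin{theorem}[Lemma 3.5 in \cite{ABCH97}]\label{thm:abch}
If the largest set that $K\subseteq[0,1]^M$ $(\ve/4)$-shatters has size $d$, then $\log Q(K,\ve)=O(d\log^2(M/\ve))$.
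\end{theorem}

\begin{theorem}[\cite{Bab16}, extending \cite{HPV89}]\label{thm:bab}
A randomized algorithm that finds a $(1/88)$-fixed point of every $79$-Lipschitz map $f:[0,1]^d\to[0,1]^d$ with probability $2/3$ needs $2^{\Omega(d)}$ queries.
\end{theorem}

\begin{theorem}[\cite{CDS17}]\label{thm:cds}
An $\tilde O(n^{-1/3}k^{11/3})$-approximate Nash equilibrium of an $n$-player, $k$-strategy anonymous game can be computed in time $\tilde O((n+k)kn^k)$.
\end{theorem}

\section{A Low-Dimensional Code}\label{sec:code}

This section proves the lemma behind all of our upper bounds. Fix a nonempty finite set $P\subseteq[0,1]^M$, and put $q=\max\{2,|P|\}$. Let $P^\delta$ be the set of points of $[0,1]^M$ within distance $\delta$ of $P$.

\begin{lemma}[Coding Lemma]\label{lem:code}
There is a dimension $D=O(\delta^{-4}\log^2M\log q)$ for which the following holds. Let $B$ be the closed Euclidean ball of radius $6$ about the origin of $\R^D$. There are maps
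\[
\Enc:\Delta_M\times P^\delta\to B,\qquad \Dec:\R^D\to\conv(P)
\]
such that:
\begin{enumerate}
\item $\Enc$ is continuous.
\item $\|\Dec(y)-\Dec(y')\|_\infty\le\lambda\|y-y'\|_2$ for all $y,y'$, where $1\le\lambda=O(D/\delta)$.
\item $\big\langle w,\,|\Dec(\Enc(w,x))-x|\big\rangle\le78\delta$ for all $w\in\Delta_M$ and $x\in P^\delta$.
\end{enumerate}
Given $P$, the map $\Dec$ can be constructed and evaluated in time $\poly(M)\,2^{O(D)}$.
\end{lemma}

The weights $w$ range over a simplex of dimension $M-1$, which is too large. But we use $w$ only to measure the distances between points of $P$, and there are at most $q^2$ of these. Proposition~\ref{prop:gibbs} replaces $w$, continuously, by a distribution that does not underestimate these distances by much and that is close to a small family in Hellinger distance. Proposition~\ref{prop:hilbert} places a distribution and a point together in one Euclidean space. We then reduce the dimension of that space.

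\subsection{Useful Lemmas}

Let $\Phi=\{|p-p'|:p,p'\in P\}\subseteq[0,1]^M$, and note that $0\in\Phi$. Put
\[
L=\frac{\ln M}{\delta},\qquad \ell=\Big\lceil\frac{L^2}{\delta^2}\Big\rceil .
\]
Let $W$ be the set of distributions on $[M]$ that are proportional to $\exp\big(\frac L\ell(\phi_1+\dots+\phi_\ell)\big)$ for some $\phi_1,\dots,\phi_\ell\in\Phi$. Then $|W|\le q^{2\ell}$.

\begin{proposition}\label{prop:gibbs}
There is a continuous map $w\mapsto\tilde w$ from $\Delta_M$ to itself such that, for every $w$:
\begin{enumerate}
\item[(a)] $\ip w\phi\le\ip{\tilde w}\phi+\delta$ for all $\phi\in\Phi$;
\item[(b)] $\|\sqrt v-\sqrt{\tilde w}\|_2\le\delta$ for some $v\in W$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathsf u$ be the uniform distribution on $[M]$, and let $\tilde w$ minimize
\[
\KL(v\|\mathsf u)+L\max_{\phi\in\Phi}\ip{w-v}\phi
\]
over $v\in\Delta_M$. The objective is jointly continuous in $(v,w)$ and strictly convex in $v$. So the minimizer is unique and depends continuously on $w$. At $v=w$ the objective is at most $\ln M$. Since relative entropy is nonnegative, $L\max_\phi\ip{w-\tilde w}\phi\le\ln M$, which is (a).

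By the minimax theorem, there is $\bar\phi\in\conv(\Phi)$ such that $\tilde w$ minimizes $\KL(v\|\mathsf u)-L\ip v{\bar\phi}$. Hence $\tilde w$ is proportional to $e^{L\bar\phi}$. Draw $\phi_1,\dots,\phi_\ell\in\Phi$ independently from a distribution with mean $\bar\phi$, and put
\[
Y=\frac L\ell\sum_{j=1}^\ell(\phi_j-\bar\phi),\qquad v=\frac{\tilde w\,e^Y}{\ip{\tilde w}{e^Y}}\in W .
\]
By Hoeffding's lemma, each coordinate of $\E e^Y$ is at most $e^{L^2/(8\ell)}\le e^{\delta^2/8}$. Using $\E Y=0$ and Jensen's inequality,
\[
\E\,\KL(\tilde w\|v)=\E\ln\ip{\tilde w}{e^Y}-\E\ip{\tilde w}Y\le\ln\ip{\tilde w}{\E e^Y}\le\delta^2/8 .
\]
So some $v\in W$ has $\KL(\tilde w\|v)\le\delta^2$, and (b) follows from~\eqref{eq:metrics}.
\end{proof}

For $v\in\Delta_M$ and $p\in[0,1]^M$, define
\[
\psi(v,p)=\big(\sqrt v,\ \sqrt v\,p\big)\in\R^{2M}.
\]

\begin{proposition}\label{prop:hilbert}
For all $v,v'\in\Delta_M$ and $p,p'\in[0,1]^M$,
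\[
\tfrac12\ip v{|p-p'|}\ \le\ \|\psi(v,p)-\psi(v',p')\|_2\ \le\ 2\|\sqrt v-\sqrt{v'}\|_2+\|p-p'\|_\infty .
\]
\end{proposition}
\begin{proof}
Write $\sqrt v\,p-\sqrt{v'}\,p'=\sqrt v\,(p-p')+(\sqrt v-\sqrt{v'})\,p'$. The second term has Euclidean norm at most $\|\sqrt v-\sqrt{v'}\|_2$. The norm of the first is at most $\|p-p'\|_\infty$, and it is at least $\ip v{|p-p'|}$ by Cauchy--Schwarz. Both bounds now follow from the triangle inequality.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:code}}

Let $\mathcal C=W\times P$, and write its elements as $c=(v_c,p_c)$. Apply Lemma~\ref{lem:jl} to the points $\psi_c=\psi(v_c,p_c)$. Since $|\mathcal C|\le q^{2\ell+1}$, we obtain points $y_c\in\R^D$, where we may take $D=\Theta(\ell\log q)$. Translate them so that one is the origin. Every $\psi_c$ has norm at most $\sqrt2$, so every $y_c$ has norm at most $4\sqrt2$ and lies in $B$.

\paragraph{The encoder.}
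Given $(w,x)$, put
\[
\alpha_c=\big(2\delta-\|\sqrt{v_c}-\sqrt{\tilde w}\|_2\big)_+\big(2\delta-\|p_c-x\|_\infty\big)_+,
\qquad
\Enc(w,x)=\frac{\sum_c\alpha_cy_c}{\sum_c\alpha_c}.
\]
By Proposition~\ref{prop:gibbs}(b) and the definition of $P^\delta$, there is $o\in\mathcal C$ with
\begin{equation}\label{eq:anchor}
\|\sqrt{v_o}-\sqrt{\tilde w}\|_2\le\delta,\qquad\|p_o-x\|_\infty\le\delta .
\end{equation}
So the denominator is at least $\delta^2$, and $\Enc$ is a continuous map into $B$. If $\alpha_c>0$, then Proposition~\ref{prop:hilbert} gives $\|\psi_c-\psi_o\|_2\le2\cdot3\delta+3\delta=9\delta$, and so $\|y_c-y_o\|_2\le18\delta$. By convexity,
\begin{equation}\label{eq:enc}
\|\Enc(w,x)-y_o\|_2\le18\delta .
\end{equation}

\paragraph{The decoder.}
Put $\beta=\delta^{-1}\ln(|\mathcal C|/\delta)=O(D/\delta)$. Let $\pi(y)$ be the distribution on $\mathcal C$ with $\pi_c(y)$ proportional to $e^{-\beta\|y-y_c\|_2}$, and define
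\[
\Dec(y)=\sum_c\pi_c(y)\,p_c .
\]
When $y$ moves at unit speed, each exponent changes at rate at most $\beta$, so $\pi(y)$ moves at speed at most $2\beta$ in $\ell_1$. This proves the second claim, with $\lambda=2\beta$. The running time is polynomial in $M$, $D$ and $|\mathcal C|$.

\paragraph{The error.}
Let $y=\Enc(w,x)$, and call $c$ \emph{far} if $\|y-y_c\|_2>19\delta$. By~\eqref{eq:enc}, a far $c$ has $\pi_c(y)\le e^{-\beta\delta}\pi_o(y)\le\delta/|\mathcal C|$. So the far elements have total weight at most $\delta$.

If $c$ is not far, then $\|\psi_c-\psi_o\|_2\le\|y_c-y_o\|_2\le37\delta$. The vector $\phi=|p_c-p_o|$ belongs to $\Phi$, and
\begin{align*}
\ip{v_o}\phi&\le74\delta &&\text{by Proposition~\ref{prop:hilbert},}\\
\ip{\tilde w}\phi&\le75\delta &&\text{by \eqref{eq:anchor} and \eqref{eq:metrics},}\\
\ip w\phi&\le76\delta &&\text{by Proposition~\ref{prop:gibbs}(a).}
\end{align*}
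Using~\eqref{eq:anchor} once more, $\ip w{|p_c-x|}\le77\delta$. Therefore
\[
\ip w{|\Dec(y)-x|}\le\sum_c\pi_c(y)\ip w{|p_c-x|}\le77\delta+\delta .
\]
This completes the proof. \qed

\subsection{From Average Error to Maximum Error}

We now bring in the adversary. The extra variable $z$ below will be needed in Section~\ref{sec:outcome}.

\begin{proposition}\label{prop:kakutani}
Let $Z$ be a nonempty compact convex subset of a Euclidean space, and let $G:B\times Z\to P^\delta$ be continuous. Let $\mathcal Z$ be a correspondence with closed graph that assigns a nonempty convex subset of $Z$ to each $(y,z)\in B\times Z$. Then some $(y,z)\in B\times Z$ satisfies
\[
z\in\mathcal Z(y,z)\qquad\text{and}\qquad\|\Dec(y)-G(y,z)\|_\infty\le78\delta .
\]
\end{proposition}
\begin{proof}
Write $e(y,z)=|\Dec(y)-G(y,z)|$. On $B\times\Delta_M\times Z$, consider the correspondence
\[
(y,w,z)\ \mapsto\ \big\{\Enc(w,G(y,z))\big\}\times\operatorname*{arg\,max}_{w'\in\Delta_M}\ip{w'}{e(y,z)}\times\mathcal Z(y,z).
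\]
It has nonempty convex values and a closed graph, so it has a fixed point by Kakutani's theorem. At that point $w$ is a maximizer, so $\|e(y,z)\|_\infty=\ip w{e(y,z)}$. Also $y=\Enc(w,G(y,z))$, so the right side is at most $78\delta$ by Lemma~\ref{lem:code}.
\end{proof}

\section{Fixed Points and Equilibria from Covers}\label{sec:alg}

If we knew a cover $P$ of the range of $F$, Proposition~\ref{prop:kakutani} would tell us to search the ball $B$. We learn $P$ during the search. Whenever the oracle returns a point far from $P$, we add it and start again. If a whole search passes without this happening, then $P$ covers the part of the range that the argument uses.

\subsection{Proof of Theorem~\ref{thm:main}}

We may assume $\ve<1/550$, as otherwise any point will do. Put $\delta=7\ve$. Start with $P$ consisting of the oracle's answer at the given point of $K$, and repeat the following round.
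\begin{enumerate}
\item Construct $\Dec$ for $P$ and $\delta$ by Lemma~\ref{lem:code}. Put $\eta=\ve/(\lambda\Lambda)$.
\item For each $y$ in the $\eta$-grid, query the oracle at $\Dec(y)$, and call the answer $f_y$. The query is legal because $\conv(P)\subseteq K$.
\item If some $f_y$ is at distance more than $5\ve$ from $P$, add one such point to $P$ and begin a new round.
\item Otherwise, output the point $\Dec(y)$ for which $\|f_y-\Dec(y)\|_\infty$ is smallest.
\end{enumerate}

\paragraph{Running time.}
The points of $P$ are pairwise more than $5\ve$ apart. The values of $F$ that they approximate are therefore more than $3\ve$ apart, and no two of them lie in one ball of radius $\ve$. So $|P|\le Q$ at all times, and there are at most $Q$ rounds. Each round takes time $\poly(M)\,(\Lambda D/\ve)^{O(D)}$, where $D=O(\ve^{-4}\log^2M\log Q)$. We may assume $Q\le(1+1/\ve)^M$, since that many balls cover the cube. Then $\log D=O(\log(M/\ve))$, and the stated bound follows.

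\paragraph{Correctness.}
Consider the last round. Every $y\in B$ has a grid point $y'$ within Euclidean distance $\eta$, and then
\begin{equation}\label{eq:round}
\|\Dec(y)-\Dec(y')\|_\infty\le\ve,\qquad\|F(\Dec(y))-F(\Dec(y'))\|_\infty\le\ve .
\end{equation}
It follows that $F(\Dec(y))$ is within $2\ve$ of $f_{y'}$, and hence within $7\ve$ of $P$. So $F\circ\Dec$ maps $B$ continuously into $P^\delta$. Apply Proposition~\ref{prop:kakutani} with $Z$ a single point. We get $y\in B$ such that $\Dec(y)$ is a $546\ve$-fixed point of $F$. By~\eqref{eq:round}, its grid neighbor $y'$ has $\|f_{y'}-\Dec(y')\|_\infty\le549\ve$. The output has observed error at most $549\ve$, and true error at most $550\ve$. \qed

\subsection{Proof of Theorem~\ref{thm:games}}

Let $M=ns$ and $K=[0,1]^M$. For $p\in K$, let $x(p)$ be the profile in which player $i$ plays $r_\ve(p_i)$, where $p_i$ is her block of $s$ coordinates. Put $F(p)=U(x(p))$. The range of $F$ is covered by $Q$ balls of radius $\ve$. By Fact~\ref{fact:lip} and Lemma~\ref{lem:soft}, $F$ is $(4ns/\ve)$-Lipschitz.

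We simulate the $t$-th oracle call by averaging $O(\ve^{-2}\log(Mt))$ sampled payoffs per coordinate, so that its error exceeds $\ve$ with probability at most $1/(20t^2)$. With probability at least $9/10$ all calls are accurate. Theorem~\ref{thm:main} then returns, within the stated time, a point $p$ with $\|U(x(p))-p\|_\infty\le550\ve$. Every action played in $x(p)$ is within $\ve$ of the best according to $p$. So it is within $1101\ve$ of the best according to $U(x(p))$. \qed

\section{A Lower Bound for Fixed Points}\label{sec:lower}

We prove Theorem~\ref{thm:lower}. Put $\gamma=\ve/4$, and let $I$ be a largest set that $K$ $\gamma$-shatters, with witness $t$. By Theorem~\ref{thm:abch}, its size is $d=\Omega(\log Q/\log^2(M/\ve))$. If $d$ is below a fixed constant, the claimed bound is zero for small enough $c$. So assume that $d$ is large.

We first observe that the projection $K_I$ contains the cube $t+[-\gamma,\gamma]^I$. Indeed, for any $h\in\R^I$, choosing $\sigma$ to match the signs of $h$ gives $x\in K$ with $\ip h{x_I-t}\ge\gamma\|h\|_1$. Thus no hyperplane separates a point of the cube from the compact convex set $K_I$.

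For each $\xi\in\{0,1\}^I$, choose $x^\xi\in K$ whose projection is $t+\gamma(2\xi-\mathbf 1)$. For $b\in[0,1]^I$, let $g(b)=\E\,x^\xi$, where the $\xi_j$ are independent bits with means $b_j$. Then $g$ maps $[0,1]^I$ into $K$ and is $d$-Lipschitz. For $x\in K$, let $\tau(x)$ be the vector $\frac12\mathbf 1+(x_I-t)/(2\gamma)$, with each coordinate clipped to $[0,1]$. Then $\tau$ is $(2/\ve)$-Lipschitz, and $\tau(g(b))=b$.

Given a $79$-Lipschitz map $f:[0,1]^I\to[0,1]^I$, put $F=g\circ f\circ\tau$. This is a $(158M/\ve)$-Lipschitz self-map of $K$, and a query to $F$ costs one query to $f$. If $x$ is an $(\ve/176)$-fixed point of $F$, then
\[
\|f(\tau(x))-\tau(x)\|_\infty=\|\tau(F(x))-\tau(x)\|_\infty\le\frac2\ve\cdot\frac\ve{176}=\frac1{88}.
\]
By Theorem~\ref{thm:bab}, finding such an $x$ takes $2^{\Omega(d)}$ queries. \qed

\section{An Approximation Scheme for Common-Outcome Games}\label{sec:outcome}

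We outline the proof of Theorem~\ref{thm:outcome}. Each player has a \emph{default} strategy, which is a soft best response to payoffs read from a code word $y$. These payoffs ignore her effect on the outcome. If the default is noticeably worse than a true best response, she moves probability to a true best response, but always leaves a little on the default. She is then mixing between strategies that the outcome can tell apart, which limits the total probability moved. Finally, we sparsify the moved probability by sampling. The result is an approximate equilibrium described by $y$ and a short list of player-action pairs.

\subsection{Preliminaries for Common-Outcome Games}

Let $M=ns$. For a mixed profile $x$, let $\mu(x)$ be the distribution of the outcome. Let $\mu_{i,a}(x)$ be its distribution when player $i$ switches to $a$. We drop $x$ when it is clear. Then $U_{i,a}=\ip{u_i(a,\cdot)}{\mu_{i,a}}$. Define
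\[
V_{i,a}=\ip{u_i(a,\cdot)}{\mu},\qquad\rho_{i,a}=\dtv(\mu_{i,a},\mu).
\]
Thus $V_{i,a}$ is the payoff that ignores the effect of player $i$ on the outcome, and $|U_{i,a}-V_{i,a}|\le\rho_{i,a}$.

\begin{lemma}\label{lem:pivotal}
Every mixed profile satisfies $\sum_{i,a}x_i(a)\rho_{i,a}^2\le\frac12\ln N$.
\end{lemma}
\begin{proof}
Let $A_1,\dots,A_n$ be the sampled actions. By~\eqref{eq:metrics},
\[
I(A_i;\omega)=\sum_ax_i(a)\,\KL(\mu_{i,a}\|\mu)\ge2\sum_ax_i(a)\rho_{i,a}^2 .
\]
The actions are independent, so $\sum_iI(A_i;\omega)\le I(A_1,\dots,A_n;\omega)\le\ln N$.
\end{proof}

The vector $V(x)$ is a convex combination of the $N$ vectors $(u_i(a,\omega))_{i,a}$, for $\omega\in\Omega$. Let $P$ be the set of all averages of $\lceil\ln(4M)/(2\delta^2)\rceil$ of these vectors. By Lemma~\ref{lem:sample}, $V(x)\in P^\delta$ for every $x$. Apply Lemma~\ref{lem:code} to $P$. We obtain a decoder with
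\begin{equation}\label{eq:dim}
D=O(\delta^{-6}\log^3M\log N).
\end{equation}

The default strategy of player $i$ is $d_i(y)=r_\delta(\Dec(y)_i)$, where $\Dec(y)_i$ is her block of coordinates. A \emph{correction} is a tuple $z=(z_1,\dots,z_n)$ of nonnegative vectors in $\R^s$ with $\|z_i\|_1\le1$. It defines the profile $x(y,z)$ by
\[
x_i(y,z)=(1-\|z_i\|_1)\,d_i(y)+z_i .
\]

\subsection{Existence of a Succinct Equilibrium}

\begin{proposition}\label{prop:mass}
There are $y\in B$ and a correction $z$ such that $x(y,z)$ is a $159\delta$-approximate Nash equilibrium and $\sum_i\|z_i\|_1\le\ln N/(2\delta^3)$.
\end{proposition}
\begin{proof}
Let $Z$ be the set of corrections with $\|z_i\|_1\le1-\delta$ for all $i$. Let $G(y,z)=V(x(y,z))$. Let $\mathcal Z(y,z)$ be the set of $z'\in Z$ that maximize
\[
\sum_{i,a}z_i'(a)\big(U_{i,a}-\ip{d_i(y)}{U_i}-159\delta\big),
\]
where $U$ is evaluated at $x(y,z)$. The objective is linear in $z'$ and continuous in all variables, so Proposition~\ref{prop:kakutani} applies. Take the pair $(y,z)$ that it provides. Write $d_i=d_i(y)$ and $t_i=\|z_i\|_1$, and let $g_i=\max_aU_{i,a}-\ip{d_i}{U_i}$ be the regret of the default. The optimality of $z$ says three things:
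\begin{itemize}
\item $z_i$ is supported on exact best responses;
\item if $t_i>0$, then $g_i\ge159\delta$;
\item if $g_i>159\delta$, then $t_i=1-\delta$.
\end{itemize}
By the first, the largest regret of player $i$ is $(1-t_i)g_i$. By the third, this is at most $159\delta$.

It remains to bound $\sum_it_i$. Suppose that $z_i(a)>0$. Then $U_{i,a}-\ip{d_i}{U_i}=g_i\ge159\delta$. On the other hand, $\|\Dec(y)-V\|_\infty\le78\delta$, and $d_i$ is supported on actions within $\delta$ of the best according to $\Dec(y)$. So $V_{i,a}-\ip{d_i}{V_i}\le157\delta$. Subtracting,
\[
\rho_{i,a}+\ip{d_i}{\rho_i}\ge2\delta .
\]
If $\ip{d_i}{\rho_i}\ge\delta$, then $\sum_bx_i(b)\rho_{i,b}^2\ge(1-t_i)\delta^2\ge\delta^3$ by Jensen's inequality. Otherwise $\rho_{i,a}\ge\delta$ for every $a$ in the support of $z_i$, and $\sum_bx_i(b)\rho_{i,b}^2\ge t_i\delta^2$. In both cases the sum is at least $t_i\delta^3$. Summing over $i$ and using Lemma~\ref{lem:pivotal} finishes the proof.
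\end{proof}

Put $m=\lceil2\delta^{-2}\ln(4M)\rceil$. Call a correction \emph{sparse} if its entries are multiples of $1/m$ and sum to at most $\delta^{-3}\ln N$. A sparse correction is a multiset of at most $m\delta^{-3}\ln N$ player-action pairs, so there are $N^{O(\delta^{-5}\log^2M)}$ of them.

\begin{proposition}\label{prop:sparse}
There are $y\in B$ and a sparse correction $z'$ such that $x(y,z')$ is a $160\delta$-approximate Nash equilibrium.
\end{proposition}
\begin{proof}
Take $(y,z)$ from Proposition~\ref{prop:mass}, and let $x=x(y,z)$. For each player $i$ and each $j\in\mathbb Z_m$, independently draw a strategy $\sigma_{i,j}$ as follows. With probability $z_i(a)$ it is the pure action $a$, and we call the draw \emph{special}. With the remaining probability it is $d_i(y)$. Let $z_i'(a)$ be the number of special draws of $a$ by player $i$, divided by $m$. Then $x'=x(y,z')$ has $x_i'=\frac1m\sum_j\sigma_{i,j}$. By Markov's inequality, $z'$ is sparse with probability at least $1/2$.

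Fix a regret function $R=R_{i,a}$. Since $R$ is affine in each player's strategy,
\[
R(x')=\E_{h\in\mathbb Z_m^n}\Big[\frac1m\sum_{j\in\mathbb Z_m}R(\sigma_{1,j+h_1},\dots,\sigma_{n,j+h_n})\Big],
\]
where $h$ is uniform. For fixed $h$, the $m$ terms use disjoint sets of draws. They are independent, lie in $[-1,1]$, and have mean $R(x)$. By Jensen's inequality over $h$ and Hoeffding's lemma,
\[
\E\,e^{\theta(R(x')-R(x))}\le e^{\theta^2/(2m)}\qquad\text{for all }\theta>0 .
\]
Taking $\theta=m\delta$ gives $\Pr[R(x')>R(x)+\delta]\le e^{-m\delta^2/2}\le1/(4M)$. There are $M$ regret functions. So with probability at least $1/4$, $z'$ is sparse and no regret increases by more than $\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:outcome}}

Put $\delta=\ve/163$ and $\eta=\delta^2/(4M\lambda)$. The algorithm lists the profiles $x(y,z')$, for all $y$ in the $\eta$-grid and all sparse corrections $z'$. It estimates every regret of every listed profile to within $\delta$ by sampling, with total failure probability at most $1/10$. It outputs the profile whose largest estimated regret is smallest.

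Moving $y$ by $\eta$ changes each default by at most $4s\lambda\eta/\delta=\delta/n$ in $\ell_1$, by Lemma~\ref{lem:soft}. It therefore changes each regret by at most $\delta$, by Fact~\ref{fact:lip}. So Proposition~\ref{prop:sparse} shows that the list contains a $161\delta$-approximate equilibrium, and the output is a $163\delta$-approximate equilibrium.

The running time is polynomial in $M$, $N$ and the bound
\[
(MD/\delta)^{O(D)}\cdot N^{O(\delta^{-5}\log^2M)}
\]
on the length of the list. If $\ln N\le M$, then $\log D=O(\log(M/\delta))$ by~\eqref{eq:dim}, and this is $N^{O(\ve^{-6}\log^4(M/\ve))}$. If $\ln N>M$, we instead list all profiles whose probabilities are multiples of $1/\lceil M/\delta\rceil$. There are $N^{O(\log(M/\delta))}$ of them, and one is a $\delta$-approximate equilibrium by Nash's theorem and Fact~\ref{fact:lip}. \qed

\subsection{Anonymous Games and Private Types}

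\begin{proof}[Proof of Corollary~\ref{cor:anon}]
Let $C$ be a large constant. If $n\ge(k/\ve)^C$, use Theorem~\ref{thm:cds}. Its running time is $S^{O(1)}$, because $S\ge\binom{n+k-2}{k-1}\ge n^{(k-1)/2}$.

Otherwise, let the outcome $\omega$ be the histogram of all $n$ actions. Let $u_i(a,\omega)$ be the payoff of action $a$ against the histogram $\omega-e_a$, or $0$ if $\omega_a=0$. This presents the game as a common-outcome game with $s=k$ and $N=\binom{n+k-1}{k-1}\le\min\{S,(n+1)^k\}$. Since $\log n=O(\log(k/\ve))$, Theorem~\ref{thm:outcome} gives both bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bayes}]
Now let $M=nTs$, with one coordinate for each player $i$, type $\theta$ and action $a$. Given $p\in[0,1]^M$, let type $\theta$ of player $i$ play $r_\delta(p_{i,\theta})$ with probability $1-\delta$, and a uniform action otherwise. Averaging over the types gives a mixed profile $x$ with $x_i(a)\ge\delta/s$. Define
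\[
F(p)_{i,\theta,a}=\ip{u_i(\theta,a,\cdot)}{\mu_{i,a}(x)} .
\]
Since types are independent, this is the expected payoff of action $a$ for that type. The map $F$ is $(4ns/\delta)$-Lipschitz, and an oracle for it can be simulated by sampling as in the proof of Theorem~\ref{thm:games}.

By Lemma~\ref{lem:pivotal}, at most $J=s\ln N/(2\delta^3)$ pairs $(i,a)$ have $\rho_{i,a}>\delta$. To specify $F(p)$ to within $2\delta$, it suffices to list these pairs and to give $O(\delta^{-2}\log M)$ outcomes for $\mu$ and for each listed $\mu_{i,a}$, as in Lemma~\ref{lem:sample}. So the range of $F$ is covered by $Q$ balls of radius $2\delta$, where $\log Q=O(s\,\delta^{-5}\log^2N\log M)$. Theorem~\ref{thm:main} finds an $O(\delta)$-fixed point $p$. Under the corresponding strategies every type has regret $O(\delta)$. Take $\delta$ to be a small constant multiple of $\ve$.
\end{proof}

\subsection{Limits of Theorem~\ref{thm:outcome}}\label{sec:limits}

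Any game with payoffs in $[0,1]$ can be written as a common-outcome game with $N=2^n$. Let the outcome be $n$ independent bits whose means are the payoffs, and pay player $i$ the $i$-th bit. Known lower bounds then give the following, for a small constant $\ve$.
\begin{itemize}
\item Two-action games need $2^{\Omega(n)}$ payoff queries~\cite[Corollary 1.9]{Rub16}. So $N^{\Omega(1)}$ samples of the outcome are necessary, even for $s=2$.
\item Two-player games need time $s^{\log^{1-o(1)}s}$ under ETH for {\tt PPAD}~\cite[Theorem 1.2]{Rub16}, where for randomized algorithms we assume the randomized form of the hypothesis. So polynomial time is impossible, even for $n=2$ and $N=4$.
\end{itemize}
It also matters that the outcome is common. If each player may have her own signal with a constant number of values, the model contains two-action graphical games of degree three. These are {\tt PPAD}-hard at constant $\ve$~\cite{Rub18}.

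\section{Open Problems}

We close with three questions that our methods leave open.
\begin{enumerate}
\item {\bf Well-supported equilibria with a common outcome.} In Proposition~\ref{prop:mass}, a player who corrects her default keeps probability $\delta$ on it. Without this, all $n$ players could be pivotal at once. Can well-supported equilibria of common-outcome games be found in quasi-polynomial time?

\item {\bf Polynomial time with few actions.} The quasi-polynomial lower bound above uses many actions. Is there a polynomial-time approximation scheme when $s$ is fixed and $N=\poly(n)$? We do not know the answer even when $s=2$ and the outcome is a weighted sum of the actions.

\item {\bf The right exponent.} Theorems~\ref{thm:main} and~\ref{thm:lower} differ by polylogarithmic factors in the exponent. What are the correct powers of $\log M$ and $1/\ve$? A small enough power of the logarithm could bring Theorem~\ref{thm:outcome} in line with the $s^{O(\log s/\ve^2)}$ bound of~\cite{LMM03} for two players.
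\end{enumerate}

\end{document}
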